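\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{noitemsep}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Bscr}{\mathcal{B}}
\newcommand{\Cscr}{\mathcal{C}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\Uscr}{\mathcal{U}}
\newcommand{\Vscr}{\mathcal{V}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sym}{\mathrm{Sym}}
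\newcommand{\Surj}{\mathrm{Surj}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mm}{/\!\!/}
\newcommand{\we}{\simeq}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\title{$\bE_\infty$-descendability and chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
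\noindent
We prove that descendability and $\bE_\infty$-descendability agree for algebras over a $p$-local $\bE_\infty$-ring $R$ if and only if $R$ has finite chromatic height. As applications, we lift the Hopkins--Ravenel theorem from spectra to $\bE_\infty$-rings and show that $\KO\to\KU$ is $\bE_\infty$-descendable, answering a question of Antieau and Stefanich.
\end{abstract}

\section{Introduction}

Let $R\to S$ be a map of $\bE_\infty$-rings with \v{C}ech complex $S^\bullet$. It is descendable, in the sense of Mathew~\cite{mathew}, when $R$ splits off some partial totalization $\Tot^m(S^\bullet)$ as an $R$-module. In~\cite{as}, Antieau and Stefanich call it $\bE_\infty$-descendable when $R$ splits off some $\Tot^m(S^\bullet)$ as an $\bE_\infty$-ring. The first condition makes the $\Tot$-tower pro-constant in modules, and so gives descent for exact functors of modules. The second makes it pro-constant in $\bE_\infty$-rings, and so gives descent for all functors of $\bE_\infty$-rings which preserve finite limits.

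Antieau and Stefanich verify the stronger condition for several kinds of maps in commutative algebra, among them faithfully flat maps out of finite-dimensional Noetherian $\bQ$-algebras. They leave open whether the two conditions ever differ, and single out two test cases from homotopy theory, $\KO\to\KU$ and $\bF_p^{\B\bZ/p^a}\to\bF_p^{\B\bZ/p}$; these are problems (a), (b), and (c) of their introduction. Their main technique is to kill negative homotopy groups one degree at a time, which has no counterpart for periodic ring spectra.

In this paper, we determine the $p$-local bases over which the two conditions agree. Recall that a $p$-local spectrum is $L_n^f$-local if its tensor product with a finite spectrum of type $n+1$ vanishes. This includes all $L_n$-local, $K(n)$-local, and $T(n)$-local spectra.

\begin{theorem}[Corollary~\ref{cor:characterization}]\label{thm:intro}
The following conditions on a $p$-local $\bE_\infty$-ring $R$ are equivalent.
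\begin{enumerate}
\item[{\em (i)}] Every descendable map between $\bE_\infty$-$R$-algebras is $\bE_\infty$-descendable.
\item[{\em (ii)}] $R\otimes\bF_p\we 0$.
\item[{\em (iii)}] $R$ is $L_n^f$-local for some $n\geq 0$.
\end{enumerate}
\end{theorem}

The substance of the theorem is that (iii) implies (i). This implication needs no finiteness or flatness hypotheses, holds in any stable symmetric monoidal setting, and is uniform. For a commutative algebra $A$, write $\ind(A)$ for the least $m\geq1$ such that the unit of $\Tot^{m-1}(A^\bullet)$ has a retraction, and $\ind_\infty(A)$ for the least $m$ such that it has a retraction of commutative algebras.

\begin{theorem}[Theorem~\ref{thm:height}]\label{thm:intro_height}
For every prime $p$ and every $n\geq 0$ there is a constant $C(n,p)$ with the following property. If $A$ is a commutative algebra in an $L_n^f\bS$-linear presentably symmetric monoidal stable $\infty$-category, then
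$$\ind(A)\leq\ind_\infty(A)\leq C(n,p)\cdot\ind(A).$$
\end{theorem}

The fundamental descendable map of chromatic homotopy theory is the unit $L_n\bS\to E_n$ of Morava $E$-theory. Its descendability is the theorem of Hopkins and Ravenel behind the smash product theorem; see~\cite[Ch.~8]{ravenel} and~\cite[Thm.~4.18]{mathew}. We obtain a multiplicative refinement.

\begin{corollary}[Corollary~\ref{cor:hr}]
At every prime and every height, $L_n\bS$ is a retract, as an $\bE_\infty$-ring, of a finite stage of its $E_n$-based Adams tower.
\end{corollary}

At height one our constants do not depend on $p$, and this gives an integral result.

\begin{theorem}[Theorem~\ref{thm:ko}]
Every descendable map between $\bE_\infty$-$\KO$-algebras is $\bE_\infty$-descendable. In particular, $\KO\to\KU$ is $\bE_\infty$-descendable.
\end{theorem}

The same conclusion holds for many finite Galois extensions, such as $\TMF[1/m]\to\TMF(m)$; see Corollary~\ref{cor:galois}. On the other hand, $\bF_p^{\B\bZ/p^a}\to\bF_p^{\B\bZ/p}$ is not $\bE_\infty$-descendable for $a\geq 2$, even after base change to any nonzero $\bF_p$-algebra (Proposition~\ref{prop:charp}). This is the easy direction of Theorem~\ref{thm:intro}.

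\medskip
Our proof of Theorem~\ref{thm:intro_height} is by obstruction theory in a universal example. One may assume that the unit of $A$ splits. The algebra $\Tot^{N-1}(A^\bullet)$ has an $\bE_\infty$-cell structure whose $k$th cell is a partition complex, desuspended by $N-1$ copies of the permutation representation of $\Sigma_k$. There are infinitely many cells, and a single $N$ has to work for all of them. We form the universal example over the $p$-complete sphere, without localizing. There the Segal conjecture makes the obstructions vanish for degree reasons, except along the fixed points of large elementary abelian subgroups of $\Sigma_k$. We remove what remains by attaching cells to the universal example along maps which become null at height $n$. Each attachment lowers connectivity, and hence endangers all later steps. The main point is that the loss at step $k$ can be bounded by a polynomial in the $p$-adic valuation of $k$. The accumulated loss is then linear in $k$, and is absorbed by the desuspension.

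The idea of passing to a high power of an ideal so that multiplicative obstructions vanish for degree reasons in an auxiliary category comes from Burklund's work on $\bE_m$-structures on quotients~\cite{burklund}, where the power required grows with $m$. That only elementary abelian groups of rank at most $n$ should matter at height $n$ is familiar from Arone--Mahowald~\cite{am} and Mathew--Naumann--Noel~\cite{mnn2}. We use it in the form of the blueshift theorem of~\cite{bhnnns}. The fixed points of partition complexes were determined by Arone--Dwyer--Lesh~\cite{adl} and Arone--Brantner~\cite{ab}. In the rational case, which we need for a fracture argument, no cells have to be attached; that case is reminiscent of Hess's theorem comparing module and algebra retractions in rational homotopy theory~\cite{hess}.

Two problems are left open.
\begin{enumerate}
\item[(a)] Can $C(n,p)$ be chosen independently of $p$? Our method does not show that all descendable maps of integral $\TMF$-algebras are $\bE_\infty$-descendable.
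\item[(b)] What is $\ind_\infty$ for $\KO\to\KU$? We show only that it is at most $423$.
\end{enumerate}

\paragraph{Outline.}
Section~\ref{sec:joins} isolates the consequence of finite height that we use. Section~\ref{sec:cells} constructs the cell structure and Section~\ref{sec:weights} sets up the connectivity estimates. In Section~\ref{sec:partitions} we show how to kill one obstruction. The main theorem and its applications are in Section~\ref{sec:main}, and the converse is in Section~\ref{sec:charp}.

\section{Joins and Euler classes}\label{sec:joins}

A \emph{tensor category} is a presentably symmetric monoidal stable $\infty$-category, and a \emph{tensor functor} is a symmetric monoidal left adjoint. A tensor category is $R$-linear if it is equipped with a tensor functor from the $\infty$-category $\D(R)$ of $R$-modules. Algebras are always commutative. An \emph{augmentation} of $A$ is an algebra map $A\to\one$, and $A$ is \emph{split} if $\one\to A$ has a retraction in the underlying category. We write $\Cscr^{\B G}=\Fun(\B G,\Cscr)$, and $\rho_k$ for the $k$-dimensional real permutation representation of $\Sigma_k$.

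\begin{definition}[Joins]
The join of algebras $A$ and $A'$ is $A*A'=A\times_{A\otimes A'}A'$.
\end{definition}

The tensor product preserves finite limits of algebras in each variable. Hence the join of $A_1,\ldots,A_N$, with any bracketing, is the limit of $\bigotimes_{i\in U}A_i$ over the nonempty subsets $U\subseteq\{1,\ldots,N\}$. Joins are preserved by tensor functors. If $I=\fib(\one\to A)$, then
$$(A^{*m})^{*N}\we A^{*mN},\qquad A^{*N}\we\Tot^{N-1}(A^\bullet),\qquad\fib(\one\to A^{*N})\we I^{\otimes N};$$
see~\cite[Prop.~2.14]{mnn} and its proof. Thus $\ind(A)$ is the least $m$ such that $A^{*m}$ is split, and $\ind_\infty(A)$ is the least $m$ such that $A^{*m}$ has an augmentation. The algebra $A$ is descendable exactly when $\ind(A)<\infty$. It is $\bE_\infty$-descendable exactly when $\ind_\infty(A)<\infty$, by~\cite[Prop.~2.3]{as}, whose proof applies in any tensor category.

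\begin{lemma}\label{lem:fracture}
Let $J$ be a set of primes. Suppose that there are algebra maps $A^{*a}\to\one^\wedge_p$ for all $p\in J$ and an algebra map $A^{*b}\to\one[J^{-1}]$. Then $A^{*(a+b)}$ has an augmentation.
\end{lemma}

\begin{proof}
Put $\widehat\one=\prod_{p\in J}\one^\wedge_p$. Every prime in $J$ acts invertibly on the fiber of $\one\to\widehat\one$, so $\one\we\widehat\one*\one[J^{-1}]$. Take the join of $A^{*a}\to\widehat\one$ and $A^{*b}\to\one[J^{-1}]$.
\end{proof}

\begin{definition}[Boundedness]\label{def:bounded}
Let $n,c\geq 0$ and $E=(\bZ/p)^{n+1}$. A tensor category $\Cscr$ is \emph{$(n,c)$-bounded at $p$} if there is a finite $E$-CW complex $K$ of dimension at most $c$ such that $K^E=\emptyset$ and $\one\to\one^K$ has a retraction in $\Cscr^{\B E}$.
\end{definition}

This property passes from the source of a tensor functor to its target. If $K=S(V)$ is the unit sphere of a representation, then the retraction exists exactly when the Euler class $a_V\colon S^{-V}\otimes\one\to\one$ is null in $\Cscr^{\B E}$.

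\begin{proposition}\label{prop:bounded}
A $p$-local $\bE_\infty$-ring $R$ satisfies $R\otimes\bF_p\we0$ if and only if it is $L_n^f$-local for some $n$. For each $n$, there is a $c$ such that $\D(L_n^f\bS)$ is $(n,c)$-bounded at $p$.
\end{proposition}

\begin{proof}
A nonzero finite $p$-local spectrum has nonzero mod $p$ homology, so an $L_n^f$-local spectrum is $\bF_p$-acyclic. Conversely, suppose $R\otimes\bF_p\we 0$. By compactness, the unit of $R$ factors through a map from $\bS_{(p)}$ to a finite $p$-local spectrum which is zero in mod $p$ homology. By the Atiyah--Hirzebruch spectral sequence, there is an $n$ such that this map is zero in $K(h)$-homology for all $h>n$. So $K(h)\otimes R\we0$ for $n<h\leq\infty$. If $F$ has type $n+1$, then the ring spectrum $R\otimes F\otimes F^\vee$ is $K(h)$-acyclic for $0\leq h\leq\infty$. It vanishes by the nilpotence theorem~\cite[Thm.~3]{hs}, and hence so does its module $R\otimes F$.

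For the second claim, let $V$ be the reduced regular representation of $E=(\bZ/p)^{n+1}$. The blueshift theorem~\cite[Thm.~1.5]{bhnnns} says in particular that the geometric $E$-fixed points of the Borel $E$-spectrum associated with $L_n^f\bS$ vanish. These fixed points are the colimit over $j$ of $(S^{jV}\otimes L_n^f\bS)^{hE}$ along multiplication by $a_V$. Hence $a_{jV}=a_V^j$ is null for some $j$, and we take $K=S(jV)$.
\end{proof}

\begin{example}\label{ex:ko}
Let $E=(\bZ/p)^2$ and let $V$ be a sum of $p+1$ complex characters $\chi$ whose kernels are the subgroups of order $p$. Each element of $E$ lies in one of these kernels, so $\prod_\chi(1-\chi)=0$ in the representation ring. By the Thom isomorphism, $a_V$ is null over $\KU$. The fiber of $\KO\to\KU$ is $\eta\colon\Sigma\KO\to\KO$ by Wood's theorem, so over $\KO$ the class $a_V$ is divisible by $\eta$. Now $2\eta=0$ and $\eta^3=0$ in $\pi_*\KO$. Therefore $\D(\KO_{(p)})$ is $(1,2p+1)$-bounded at odd $p$, using $S(V)$, and $\D(\KO_{(2)})$ is $(1,17)$-bounded at $2$, using $S(3V)$. We also see that $\ind(\KU)\leq 3$ in $\D(\KO)$.
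\end{example}

\section{Cell structures}\label{sec:cells}

Given an algebra $W$ and a map $Y\to W$ of underlying objects, let $W\mm Y=W\otimes_{\Sym(Y)}\one$, where $Y\to\one$ is zero. An algebra map $W\to W'$ extends over $W\mm Y$ if and only if $Y\to W'$ is null. Placing $W$ in filtration $0$ and $Y$ in filtration $1$ gives an exhaustive increasing filtration of $W\mm Y$ with graded pieces
\begin{equation}\label{eq:gr}
W\otimes\Sym^m(\Sigma Y),\qquad m\geq0.
\end{equation}

\begin{notation}\label{not:universal}
For a tensor category $\Vscr$, let $\Uscr(\Vscr)=\Fun(\Fin^\op,\Vscr)$, with Day convolution for the disjoint union of finite sets. Let $\bA$ be the algebra represented by the one-point set and let $\bM=\cofib(\one\to\bA)$. We write $\hom$ for $\Vscr$-valued mapping objects and use the following facts.
\begin{enumerate}
\item[(1)] Given a tensor functor $\iota\colon\Vscr\to\Cscr$ and an algebra $A$ in $\Cscr$, there is a tensor functor $\Uscr(\Vscr)\to\Cscr$ which extends $\iota$ and sends $\bA$ to $A$. Indeed, $\Fin$ is the free symmetric monoidal $\infty$-category on an algebra; see~\cite[Secs.~2.2.4 and 4.8.1]{ha}.
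\item[(2)] Restriction to symmetric sequences is a tensor functor, so that
$$(Y\otimes Y')(S)\we\bigoplus_{U\subseteq S}Y(U)\otimes Y'(S\smallsetminus U).$$
Indeed, restriction is lax symmetric monoidal and preserves colimits, and the formula is clear on representables.
\item[(3)] We have $\hom(\bA^{\otimes S},Y)\we Y(S)$. Hence $\hom(\bM^{\otimes S},Y)$ is the total fiber of the cube $\{Y(U)\}_{U\subseteq S}$.
\item[(4)] The value $\bM(S)$ is zero for $S=\emptyset$ and is the unit otherwise. Hence $\bM^{\otimes U}(S)$ is free on the set $\Surj(S,U)$ of surjections.
\end{enumerate}
\end{notation}

For a finite poset $L$ with least element $\hat0$ and greatest element $\hat1$, let $\Bscr(L)$ be the pointed space obtained from $|L|$ by collapsing the chains which do not contain both $\hat0$ and $\hat1$. This is $S^0$ if $\hat0=\hat1$, and otherwise it is the double suspension of $|L\smallsetminus\{\hat0,\hat1\}|$. Let $\Pscr_k$ be the lattice of partitions of $\{1,\ldots,k\}$, with $\hat0$ the discrete partition, and put $\Bscr_k=\Bscr(\Pscr_k)$. This is a finite pointed $\Sigma_k$-CW complex of dimension $k-1$.

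Here is a unital form of the usual filtration of the bar resolution by arity.

\begin{proposition}\label{prop:cells}
Let $T$ be an algebra in a tensor category and let $\overline T=\cofib(\one\to T)$. Then $T$ is the colimit of a sequence of algebras $\one=T_0\to T_1\to\cdots$ such that
$$T_k\we T_{k-1}\mm\big(\Sigma^{-1}\Bscr_k\otimes\overline T^{\otimes k}\big)_{h\Sigma_k}.$$
\end{proposition}

\begin{proof}
It suffices to treat $T=\bA$ in $\Uscr(\Sp)$. We first construct algebras $T_k\to\bA$ which agree with $\bA$ on sets of cardinality at most $k$. For $k=0$ we take $T_0=\one$. Given $T_{k-1}$, let $F=\fib(T_{k-1}\to\bA)$ and let $D_k$ be the $\Sigma_k$-spectrum $F(\{1,\ldots,k\})$. Since $F$ vanishes on smaller sets, (3) gives $\hom(\bM^{\otimes k},F)\we D_k$. By (4), the evaluation map
$$Y=(D_k\otimes\bM^{\otimes k})_{h\Sigma_k}\to F$$
is an equivalence on sets of cardinality at most $k$. It defines an algebra $T_k=T_{k-1}\mm Y$ over $\bA$. On such sets $T_k$ agrees with $\cofib(Y\to T_{k-1})$, by~\eqref{eq:gr} and (2), and therefore with $\bA$. It follows that $\bA$ is the colimit of the $T_k$.

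It remains to identify $D_k$. Let $x$ be the symmetric sequence given by $\bS$ in arity $1$, and let $\Psi$ be the tensor functor from $\Uscr(\Sp)$ to symmetric sequences which classifies the trivial square-zero extension $\one\oplus x$. It sends $(D_k\otimes\bM^{\otimes k})_{h\Sigma_k}$ to $D_k$ placed in arity $k$. All the algebras in the resulting cell structure on $\one\oplus x$ are $\bS$ in arity $0$, so they are canonically augmented. The cotangent fiber preserves colimits of augmented algebras and sends $\Sym(Y)$ to $Y$. Hence the cotangent fiber of $\one\oplus x$ is $\Sigma D_k$ in arity $k$. It is also computed by the monadic bar resolution, which identifies it with the bar construction of the nonunital commutative operad. In arity $k$ this is $\Sigma^\infty\Bscr_k$; see~\cite[Lem.~8.6]{ching}.
\end{proof}

We will apply this to $T=\bA^{*N}$. In that case $\overline T\we\Sigma^{1-N}\bM^{\otimes N}$. Put
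$$O_k=\Sigma^{-1}\Bscr_k\otimes S^{-(N-1)\rho_k}.$$
By adjunction, an algebra map $T_{k-1}\to W$ extends over $T_k$ if and only if a certain $\Sigma_k$-equivariant map
\begin{equation}\label{eq:obstruction}
o_k\colon O_k\to\hom(\bM^{\otimes Nk},W)
\end{equation}
is null. Here $\Sigma_k$ permutes $k$ blocks of $N$ tensor factors. The map $o_k$ is natural in $W$.

\begin{notation}
Let $W_0=\one\mm\Sigma^{-1}\bM$, formed using the fiber $\Sigma^{-1}\bM\to\one$ of the unit of $\bA$. If a tensor functor $\Phi$ sends $\bA$ to a split algebra, then $\Phi(W_0)$ has an augmentation.
\end{notation}

\begin{lemma}\label{lem:retract}
If $W$ is a $W_0$-module, then $\hom(\bM^{\otimes S},W)$ is an $\Aut(S)$-equivariant retract of $W(S)$.
\end{lemma}

\begin{proof}
The $W_0$-linear map $W_0\otimes\Sigma^{-1}\bM\to W_0$ is null, so $W_0\otimes\bM$ is a retract of $W_0\otimes\bA$ as a $W_0$-module. Take $S$-fold tensor powers over $W_0$, and then $W_0$-linear maps to $W$.
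\end{proof}

This already suffices over $\bQ$.

\begin{lemma}\label{lem:rational}
If $A$ is a split algebra in a $\bQ$-linear tensor category, then $A*A$ has an augmentation.
\end{lemma}

\begin{proof}
It is enough to find an algebra map $\bA^{*2}\to W_0$ in $\Uscr(\D(\bQ))$. By~\eqref{eq:gr} and (4), the values of $W_0$ are connective. Hence so is $\hom(\bM^{\otimes 2k},W_0)$, by Lemma~\ref{lem:retract}. For $N=2$, the rational homology of $O_k$ lies in degrees at most $-2$. Since $\bQ[\Sigma_k]$ is semisimple, all the obstructions~\eqref{eq:obstruction} are null.
\end{proof}

\section{Weights}\label{sec:weights}

In this section and the next, $p$ is a fixed prime, $\Vscr$ is the tensor category of $p$-complete spectra, and $\Lambda=\bS^\wedge_p$ is its unit. Spaces and spectra are implicitly completed when viewed in $\Vscr$.

\begin{definition}[Weight]
Let $G$ be a finite group and $a\in\bZ$. An object of $\Vscr^{\B G}$ has \emph{weight $\geq a$} if it lies in the smallest full subcategory which is closed under extensions and retracts and which contains $\Sigma^i\Lambda[X]$ for all $i\geq a$ and all finite $G$-sets $X$.
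\end{definition}

No infinite colimits are allowed in this definition. By checking on generators, we see that induction and restriction preserve lower bounds on weight and that tensor products add them. A finite pointed $G$-CW complex has weight $\geq0$. If it has dimension at most $c$, then its dual has weight $\geq-c$, because $\Lambda[X]$ is self-dual. In particular, for a real representation $V$, the sphere $S^V$ has weight $\geq\dim V^G$ and $S^{-V}$ has weight $\geq-\dim V$.

\begin{lemma}\label{lem:segal}
If $Z\in\Vscr^{\B G}$ has weight $\geq a$ and $V$ is a real representation of $G$, then $(S^V\otimes Z)^{hG}$ is $(a+\dim V^G)$-connective.
\end{lemma}

\begin{proof}
We may absorb $S^V$ into $Z$, and then reduce to showing that $\Lambda[G/H]^{hG}\we\Lambda^{hH}$ is connective. By the transfer we may assume that $H$ is a $p$-group. Then the Segal conjecture, proved by Carlsson~\cite{carlsson}, identifies $\Lambda^{hH}$ with the $p$-completion of the sum of the spectra $\Sigma^\infty_+\B(N_H(J)/J)$ over conjugacy classes of subgroups $J\subseteq H$.
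\end{proof}

\begin{lemma}\label{lem:power}
If $Z\in\Vscr^{\B G}$ has weight $\geq-a$ with $a\geq0$, then $Z^{\otimes m}\in\Vscr^{\B(G\wr\Sigma_m)}$ has weight $\geq-ma$.
\end{lemma}

\begin{proof}
Since $Z^{\otimes m}\we S^{-a\rho_m}\otimes(\Sigma^aZ)^{\otimes m}$, we may assume $a=0$. Consider the class of objects for which the conclusion holds for all $m$. It contains $\Sigma^i\Lambda[X]$ for $i\geq0$, whose tensor powers are finite pointed equivariant CW complexes. It is closed under retracts. If $Z$ is an extension of $Z''$ by $Z'$, then $Z^{\otimes m}$ has a finite equivariant filtration whose graded pieces are induced from $(Z')^{\otimes j}\otimes(Z'')^{\otimes(m-j)}$. So the class is closed under extensions as well.
\end{proof}

For $s,a\geq0$, say that $Y\in\Uscr(\Vscr)$ is \emph{$(s,a)$-controlled} if $Y(S)\we0$ for $|S|<s$ and if, for every $S$, the $\Aut(S)$-object $Y(S)$ has weight $\geq-a$.

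\begin{lemma}\label{lem:controlled}
Let $Y$ be $(s,a)$-controlled and let $Y'$ be $(s',a')$-controlled.
\begin{enumerate}
\item[{\em (a)}] The object $Y\otimes Y'$ is $(s+s',a+a')$-controlled.
\item[{\em (b)}] If $s\geq1$, then $\Sym^m(Y)$ is $(ms,ma)$-controlled.
\item[{\em (c)}] If $U$ is a finite set, $G\subseteq\Aut(U)$, and $F\in\Vscr^{\B G}$ has weight $\geq-a$, then $(F\otimes\bM^{\otimes U})_{hG}$ is $(|U|,a)$-controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Notation~\ref{not:universal}(2). In (b), the group $\Sigma_m$ acts freely on the ordered partitions of $S$ into $m$ nonempty blocks. So $\Sym^m(Y)(S)$ is the sum, over unordered partitions, of the tensor product of the values of $Y$ on the blocks. The stabilizer of a partition in $\Aut(S)$ is a product of wreath products, and Lemma~\ref{lem:power} applies to each factor.

In (c), the value at $S$ is $(F\otimes\Lambda[\Surj(S,U)])_{hG}$. This vanishes for $|S|<|U|$ and is exact in $F$. Since $G$ acts freely on $\Surj(S,U)$, for $F=\Lambda[X]$ it is free on the finite $\Aut(S)$-set $(X\times\Surj(S,U))/G$.
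\end{proof}

\section{Partition complexes}\label{sec:partitions}

We begin with the equivariant form of the complementation formula of Bj\"orner and Walker. A complement of $x$ in a lattice is an element $y$ with $x\wedge y=\hat0$ and $x\vee y=\hat1$.

\begin{lemma}\label{lem:complement}
Let a finite group $G$ act on a finite lattice $L$. Let $x$ be a fixed element whose complements are pairwise incomparable. Then there is a pointed $G$-homotopy equivalence
$$\Bscr(L)\we\bigvee_y\Bscr([\hat0,y])\wedge\Bscr([y,\hat1]),$$
where $y$ runs over the complements of $x$.
\end{lemma}

\begin{proof}
This is trivial if $x$ is $\hat0$ or $\hat1$. Otherwise, let $L'$ be obtained from $L$ by deleting the complements of $x$. The right side is $\Bscr(L)/\Bscr(L')$. Bj\"orner and Walker~\cite{bw} prove that $L'\smallsetminus\{\hat0,\hat1\}$ is contractible. Applying this to the sublattices $L^H$ shows that $\Bscr(L')^H$ is contractible for every $H\subseteq G$.
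\end{proof}

Call a subgroup of $\Sigma_k$ \emph{basic} if it is an elementary abelian $p$-group acting freely on $\{1,\ldots,k\}$. Subgroups of basic subgroups are basic, and the order of a basic subgroup divides $k$. The next lemma combines results of~\cite{adl} and~\cite{ab}. We include a proof of the form we need.

\begin{lemma}\label{lem:fixed}
Let $G\subseteq\Sigma_k$ be a $p$-group and let $E\subseteq G$ be a normal subgroup.
\begin{enumerate}
\item[{\em (a)}] If $E$ is not basic, then $\Bscr_k^E$ is contractible.
\item[{\em (b)}] If $E$ is basic of rank $d$, then $\Bscr_k^E$ is $G$-homotopy equivalent to a finite wedge of spaces $\Ind_H^GY$. Here $H=E\times Q$ is a subgroup of $G$ having $E$ as a direct factor, and $Y$ is a finite pointed $H/E$-CW complex of dimension at most $k/p^d+d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Bscr_k^E=\Bscr(\Pscr_k^E)$. Let $x\in\Pscr_k^E$ be the partition into $E$-orbits and let $r$ be the number of orbits. An invariant partition $y$ is a complement of $x$ exactly when $E$ permutes its blocks transitively and each block meets each orbit once. All such blocks have cardinality $r$, so Lemma~\ref{lem:complement} applies. Fix a complement $y$, and let $J\subseteq E$ be the stabilizer of one of its blocks. It fixes that block pointwise, so it contains no nontrivial normal subgroup of $E$. In $\Pscr_k^E$, the interval $[\hat0,y]$ is isomorphic to $\Pscr_r$, and $[y,\hat1]$ is isomorphic to the lattice $[J,E]$ of intermediate subgroups.

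Let $F$ be the Frattini subgroup of $E$. No proper subgroup generates $E$ together with $F$. Hence, if $JF\neq J$, then $JF$ has no complement in $[J,E]$, and $\Bscr([J,E])$ is contractible by Lemma~\ref{lem:complement}. If $JF=J$, then $J$ contains $F$ and is therefore normal. In that case $J$ and $F$ are trivial and $E$ is basic. This proves (a).

Now let $E$ be basic. Then $[y,\hat1]$ is the subgroup lattice $\Sub(E)$, on which the stabilizer $G_y$ acts by conjugation. We claim that, for any $p$-group $\Gamma$ acting linearly on $E$, there is a $\Gamma$-equivalence $\Bscr(\Sub(E))\we\Omega_+\wedge S^d$, where $\Omega$ is a finite $\Gamma$-set whose stabilizers act trivially on $E$. This is clear for $d=0$. For $d>0$, apply Lemma~\ref{lem:complement} to an invariant hyperplane $E'$. Its complements are the lines $\ell$ with $E=\ell\oplus E'$. The stabilizer $\Gamma_\ell$ acts trivially on $\ell$, we have $\Bscr([0,\ell])=S^1$, and $[\ell,E]\cong\Sub(E')$ equivariantly for $\Gamma_\ell$. The claim follows by induction.

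Thus $\Bscr_k^E$ is equivalent to a wedge of spaces $\Ind_H^G(\Bscr_r\wedge S^d)$, where $H$ contains $E$, centralizes $E$, and stabilizes a complement $y$. Since $E$ permutes the blocks of $y$ simply transitively, $H=E\times Q$ with $Q$ the stabilizer in $H$ of one block. Finally, $r=k/p^d$.
\end{proof}

Although $\Bscr_k$ has dimension $k-1$, it has a very short filtration on whose layers the stabilizers split off.

\begin{proposition}\label{prop:layers}
Let $P\subseteq\Sigma_k$ be a Sylow $p$-subgroup and let $v$ be the $p$-adic valuation of $k$. There are pointed $P$-subcomplexes
$$X_{v+1}\subseteq X_v\subseteq\cdots\subseteq X_0=\Bscr_k$$
such that $X_{v+1}$ is contractible and $X_d/X_{d+1}$ is $P$-homotopy equivalent to a finite wedge of spaces $\Ind_H^PY$ of the following form:
\begin{enumerate}
\item[{\em (i)}] $H=E\times Q$ with $E$ basic of rank $d$;
\item[{\em (ii)}] $Y$ is a finite pointed $H$-CW complex of dimension at most $k/p^d+d-1$;
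\item[{\em (iii)}] every point of $Y$ other than the base point has stabilizer $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_d$ consist of the base point and the points whose stabilizer in $P$ is not a basic subgroup of rank less than $d$. Then $X_{v+1}$ is the union of the base point and the subcomplexes $\Bscr_k^J$ for non-basic $J\subseteq P$. These are contractible by Lemma~\ref{lem:fixed}(a) and are closed under intersection, so their union is contractible.

The quotient $X_d/X_{d+1}$ is a wedge, over the conjugacy classes of basic subgroups $E\subseteq P$ of rank $d$, of spaces induced from the normalizer $G=N_P(E)$. The space being induced is obtained from $\Bscr_k^E$ by collapsing the points whose stabilizer in $P$ is larger than $E$. A proper subgroup of a $p$-group is properly contained in its normalizer, so these are exactly the points whose stabilizer in $G$ is larger than $E$. Collapsing such points preserves pointed $G/E$-homotopy equivalences. Apply this operation to the equivalence of Lemma~\ref{lem:fixed}(b).
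\end{proof}

\begin{notation}\label{not:budget}
Fix a tensor functor $\iota\colon\Vscr\to\Cscr$, where $\Cscr$ is $(n,c)$-bounded at $p$. Put
$$\delta_d=c\binom{d}{n+1},\qquad\lambda(k)=\sum_{p^d\mid k}\delta_d,\qquad f(k)=\sum_{d\geq0}\delta_d\max\big(0,\,2\lfloor k/p^d\rfloor-1\big),\qquad\gamma=\frac{2c\,p^{n+1}}{(p-1)^{n+2}},$$
and fix an integer $N\geq n+2+\gamma$.
\end{notation}

The number $\lambda(k)$ will be the weight lost in killing the $k$th obstruction, and $f(k)$ will bound the accumulated loss.

\begin{lemma}\label{lem:budget}
We have $f(k)\leq\gamma k/p^n$. If $m\geq0$ and $k_1,\ldots,k_m$ are positive integers less than $k$ with sum at most $k$, then
$$\lambda(k)+f(k_1)+\cdots+f(k_m)\leq f(k).$$
\end{lemma}

\begin{proof}
The first claim follows from $\sum_d\binom{d}{n+1}p^{-d}=p/(p-1)^{n+2}$. For the second, we compare the coefficients of $\delta_d$. Put $t=\lfloor k/p^d\rfloor$ and $t_i=\lfloor k_i/p^d\rfloor$, and let $\sigma$ be the sum of $2t_i-1$ over the $i$ with $t_i>0$. Since $\sum t_i\leq t$, we have $\sigma\leq\max(0,2t-1)$. If $p^d$ divides $k$, we need $\sigma\leq2t-2$. In this case $t\geq1$ and every $t_i<t$, which gives the inequality when at most one $t_i$ is positive. When at least two are positive, it follows from $\sum t_i\leq t$.
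\end{proof}

\begin{lemma}\label{lem:Kd}
For $E=(\bZ/p)^d$, there is a finite $E$-CW complex $K_d$ of dimension at most $\delta_d$, with stabilizers of rank at most $n$, such that $\one\to\one^{K_d}$ has a retraction in $\Cscr^{\B E}$.
\end{lemma}

\begin{proof}
Pull back the complex $K$ of Definition~\ref{def:bounded} along each of the $\binom{d}{n+1}$ coordinate projections $E\to(\bZ/p)^{n+1}$, and let $K_d$ be the product. This is a point if $d\leq n$. The tensor product of the retractions is a retraction. A subgroup of rank greater than $n$ surjects under one of the projections, so it has no fixed points.
\end{proof}

\begin{proposition}\label{prop:kill}
Let $Z\in\Vscr^{\B\Sigma_k}$ have weight $\geq\lambda(k)-f(k)$, and let $o\colon O_k\to Z$ be any equivariant map. There is an equivariant map $g\colon Z\to Z'$ such that
\begin{enumerate}
\item[{\em (a)}] $g\circ o$ is null,
\item[{\em (b)}] $Z'$ has weight $\geq-f(k)$, and
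\item[{\em (c)}] $\iota(g)$ has a retraction in $\Cscr^{\B\Sigma_k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V=(N-1)\rho_k$ and use the notation of Proposition~\ref{prop:layers}. We construct $\Sigma_k$-equivariant maps
$$Z=Z_{v+1}\to Z_v\to\cdots\to Z_0,$$
each having a retraction after applying $\iota$, such that $Z_d$ has weight $\geq\sum_{j<d}\delta_j-f(k)$ and the map $\Sigma^{-1}X_d\otimes S^{-V}\to Z_d$ induced by $o$ is $P$-equivariantly null. These conditions hold for $d=v+1$. Once $Z_0$ is constructed we can take $Z'=Z_0$, since the transfer shows that a map in $\Vscr^{\B\Sigma_k}$ is null if its restriction to $P$ is.

Suppose that $Z_{d+1}$ is given. It has weight $\geq\delta_d-f(k)$. The map $\Sigma^{-1}X_d\otimes S^{-V}\to Z_{d+1}$ factors $P$-equivariantly through $\Sigma^{-1}(X_d/X_{d+1})\otimes S^{-V}$. Such a factorization consists of an $H$-equivariant map
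$$o_Y\colon\Sigma^{-1}Y\otimes S^{-V}\to Z_{d+1}$$
for each wedge summand $\Ind_H^PY$. Let $H=E\times Q$ act on $K_d$ through its projection to $E$.

We claim that the composite of $o_Y$ with $Z_{d+1}\to\Lambda^{K_d}\otimes Z_{d+1}$ is null. This composite is adjoint to a map
\begin{equation}\label{eq:adjoint}
\Sigma^{-1}(Y\wedge K_{d+})\to S^V\otimes Z_{d+1}.
\end{equation}
Put $r=k/p^d$, $e=\min(d,n)$, and $u=k/p^e$. The source of~\eqref{eq:adjoint} is built from cells $\Sigma^i\Lambda[H/J]$ with $i\leq r+d-2+\delta_d$ and with $J\subseteq E$ of rank at most $e$. Such a $J$ acts freely on $\{1,\ldots,k\}$, so $\dim V^J\geq(N-1)u$. By Lemma~\ref{lem:budget} we have $f(k)\leq\gamma u$, and so
$$\dim V^J+\delta_d-f(k)\geq(n+1)u+\delta_d.$$
By Lemma~\ref{lem:segal}, the spectrum $(S^V\otimes Z_{d+1})^{hJ}$ is $((n+1)u+\delta_d)$-connective. On the other hand, $r+d-e\leq rp^{d-e}=u$, so $r+d-2<u+n\leq(n+1)u$. Hence every map from one of the cells to the target is null, and the claim follows.

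Let $F_Y=\fib(\Lambda\to\Lambda^{K_d})$, an object of $\Vscr^{\B H}$. By the claim, $o_Y$ factors through $F_Y\otimes Z_{d+1}\to Z_{d+1}$. Define
$$Z_d=\cofib\Big(\bigoplus_Y\Ind_H^{\Sigma_k}(F_Y\otimes Z_{d+1})\to Z_{d+1}\Big).$$
Every $o_Y$ becomes null in $Z_d$. Since $\Sigma F_Y$ has weight $\geq-\delta_d$, the bound on the weight drops by at most $\delta_d$. Finally, $\iota$ sends $F_Y\to\Lambda$ to a null map by Lemma~\ref{lem:Kd}, and it commutes with induction and tensor products. So $\iota(Z_{d+1})\to\iota(Z_d)$ has a retraction.
\end{proof}

\section{Descendability at finite height}\label{sec:main}

\begin{theorem}\label{thm:complete}
Let $\Cscr$ be a tensor category which receives a tensor functor $\iota$ from $p$-complete spectra and which is $(n,c)$-bounded at $p$. If $A$ is a split algebra in $\Cscr$, then $A^{*N}$ has an augmentation whenever
$$N\geq n+2+\frac{2c\,p^{n+1}}{(p-1)^{n+2}}.$$
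\end{theorem}

\begin{proof}
We use Notation~\ref{not:budget}. Let $\Phi\colon\Uscr(\Vscr)\to\Cscr$ classify $A$, and let $T_0\to T_1\to\cdots$ be the cell structure of Proposition~\ref{prop:cells} on $\bA^{*N}$. We construct a sequence of algebras $W_0\to W_1\to\cdots$ in $\Uscr(\Vscr)$, compatible algebra maps $T_k\to W_k$, and compatible augmentations $\Phi(W_k)\to\one$, such that for $k\geq1$
$$W_k=W_{k-1}\mm Y_k\quad\text{with $\Sigma Y_k$ an $(Nk,f(k))$-controlled object.}$$
In the colimit, the composites $\Phi(T_k)\to\Phi(W_k)\to\one$ then give an augmentation of $A^{*N}$. For $k=0$, we have $T_0=\one$, and $\Phi(W_0)$ has an augmentation because $A$ is split.

Suppose that the construction has been carried out below $k$. We first show that
$$Z=\hom(\bM^{\otimes Nk},W_{k-1})\in\Vscr^{\B\Sigma_k}$$
has weight $\geq\lambda(k)-f(k)$. By Lemma~\ref{lem:retract}, it suffices to prove this for $W_{k-1}(S)$ with $|S|=Nk$. By repeated use of~\eqref{eq:gr}, this object is built by extensions from the values at $S$ of
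$$\Sym^{m_0}(\bM)\otimes\bigotimes_{i=1}^{k-1}\Sym^{m_i}(\Sigma Y_i),\qquad m_0,\ldots,m_{k-1}\geq0.$$
The object $\bM$ is $(1,0)$-controlled. By Lemma~\ref{lem:controlled}, such a value vanishes unless $m_0+N\sum_{i\geq1}im_i\leq Nk$, so only finitely many occur. Those which occur have weight $\geq-\sum_{i\geq1}m_if(i)$, and this number is at least $\lambda(k)-f(k)$ by Lemma~\ref{lem:budget}.

Now apply Proposition~\ref{prop:kill} to the obstruction $o_k\colon O_k\to Z$ associated with $T_{k-1}\to W_{k-1}$. Let $F$ be the fiber of the resulting map $Z\to Z'$. Then $o_k$ factors through $F$, the map $\iota(F)\to\iota(Z)$ is equivariantly null, and $\Sigma F$, being an extension of $\Sigma Z$ by $Z'$, has weight $\geq-f(k)$. Define $W_k=W_{k-1}\mm Y_k$ using the composite
\begin{equation}\label{eq:attach}
Y_k=(F\otimes\bM^{\otimes Nk})_{h\Sigma_k}\to(Z\otimes\bM^{\otimes Nk})_{h\Sigma_k}\to W_{k-1},
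\end{equation}
where the second map is evaluation. By Lemma~\ref{lem:controlled}(c), $\Sigma Y_k$ is $(Nk,f(k))$-controlled. By adjunction, $F\to\hom(\bM^{\otimes Nk},W_k)$ is null. Hence $o_k$ becomes null over $W_k$, and $T_{k-1}\to W_k$ extends over $T_k$. Finally, $\Phi$ sends the first map in~\eqref{eq:attach} to a null map, so the augmentation of $\Phi(W_{k-1})$ extends over $\Phi(W_k)$.
\end{proof}

\begin{theorem}\label{thm:height}
There is a constant $C(n,p)$ such that $\ind_\infty(A)\leq C(n,p)\cdot\ind(A)$ for every algebra $A$ in every $L_n^f\bS$-linear tensor category $\Cscr$. In particular, every descendable algebra in $\Cscr$ is $\bE_\infty$-descendable.
\end{theorem}

\begin{proof}
Choose $c$ as in Proposition~\ref{prop:bounded} and then $N$ as in Theorem~\ref{thm:complete}. These depend only on $n$ and $p$. Suppose that $A^{*m}$ is split. Both $p$-completion and rationalization are symmetric monoidal localizations of $\Cscr$. Applying Theorem~\ref{thm:complete} in the first gives an algebra map $A^{*mN}\to\one^\wedge_p$. Applying Lemma~\ref{lem:rational} in the second gives an algebra map $A^{*2m}\to\one[1/p]$. By Lemma~\ref{lem:fracture}, we can take $C(n,p)=N+2$.
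\end{proof}

\begin{corollary}\label{cor:hr}
The map $L_n\bS\to E_n$ is $\bE_\infty$-descendable. Consequently, if $F$ is a functor on $L_n$-local $\bE_\infty$-rings which preserves finite limits, then for every such ring $R$ the map
$$\{F(R)\}\to\{\Tot^mF(R\otimes E_n^{\otimes\bullet+1})\}_m$$
is an equivalence of pro-objects.
\end{corollary}

\begin{proof}
The map is descendable by the Hopkins--Ravenel theorem~\cite[Thm.~4.18]{mathew}, so Theorem~\ref{thm:height} applies. For the second claim, apply the functor $F(R\otimes-)$, which commutes with $\Tot^m$, to the resulting equivalence of pro-$\bE_\infty$-rings.
\end{proof}

For example, one can take $F=\Map_{\CAlg}(R',-)$ for an arbitrary $\bE_\infty$-ring $R'$. Thus there is an $m$, depending only on $n$ and $p$, such that an $\bE_\infty$-map $R'\to R$ exists as soon as $\Tot^m\Map_{\CAlg}(R',R\otimes E_n^{\otimes\bullet+1})$ is nonempty.

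\begin{theorem}\label{thm:ko}
For every algebra $A$ in a $\KO$-linear tensor category, $\ind_\infty(A)\leq141\cdot\ind(A)$. In particular, $\KO\to\KU$ is $\bE_\infty$-descendable, with $\ind_\infty\leq423$.
\end{theorem}

\begin{proof}
By Example~\ref{ex:ko}, the bound in Theorem~\ref{thm:complete} is $3+2\cdot17\cdot4=139$ for $p=2$. For odd $p$ it is $3+2(2p+1)p^2/(p-1)^3<19$. So, if $A^{*m}$ is split, then $A^{*139m}$ maps to $\one^\wedge_p$ for every $p$. Conclude by Lemma~\ref{lem:rational} and Lemma~\ref{lem:fracture}, with $J$ the set of all primes. The last claim follows since $\ind(\KU)\leq3$.
\end{proof}

For finite Galois extensions in the sense of Rognes~\cite{rognes}, no uniformity in $p$ is needed.

\begin{corollary}\label{cor:galois}
Let $G$ be a finite group and let $R\to S$ be a faithful $G$-Galois extension of $\bE_\infty$-rings. If $R\otimes\bF_p\we0$ for every prime $p$ dividing $|G|$, then $R\to S$ is $\bE_\infty$-descendable. In particular, $\TMF[1/m]\to\TMF(m)$ is $\bE_\infty$-descendable.
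\end{corollary}

\begin{proof}
The $R$-module $S$ is dualizable and faithful, so $R\to S$ is descendable by~\cite[Thm.~3.38]{mathew}. By Proposition~\ref{prop:bounded} and Theorem~\ref{thm:complete}, for large $a$ there are $R$-algebra maps $S^{*a}\to R^\wedge_p$ for all $p$ dividing $|G|$. By Lemma~\ref{lem:fracture}, it remains to treat the case where $|G|$ is invertible in $R$.

The Galois condition gives $S^{\otimes U}\we(S^{G^U})^{hG}$, naturally in the nonempty finite set $U$. Hence $S^{*3}\we(S^X)^{hG}$, where $X$ is the simply connected $G$-space $G*G*G$. Let $X'$ be the localization of $X$ which inverts $|G|$, so that $S^{X'}\we S^X$. The groups $\mathrm{H}^{i+1}(G;\pi_iX')$ vanish, so $X'$ has a homotopy fixed point. Evaluation at this point is an equivariant algebra map $S^{X'}\to S$, and taking homotopy fixed points gives an augmentation of $S^{*3}$.

The extension $\TMF[1/m]\to\TMF(m)$ is a faithful $\mathrm{GL}_2(\bZ/m)$-Galois extension by~\cite{mm}, and $\TMF_{(p)}$ is $L_2$-local for every $p$.
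\end{proof}

\section{Characteristic $p$}\label{sec:charp}

To finish the proof of Theorem~\ref{thm:intro} we need a counterexample over every nonzero $\bF_p$-algebra, including periodic ones. We use two facts about $p$-finite anima from~\cite[Sec.~5]{as}. First, $X\mapsto\bF_p^X$ carries finite limits of $p$-finite anima to colimits of $\bE_\infty$-$\bF_p$-algebras. Second, a pro-$p$-finite anima with no map to $\emptyset$ has a point; this is the generalized Gleason theorem~\cite[Thm.~5.4]{as} over the base $\bF_p$.

\begin{proposition}\label{prop:charp}
Let $R$ be a nonzero $\bE_\infty$-$\bF_p$-algebra, let $G=\bZ/p^a$ with $a\geq2$, and let $H\subseteq G$ be the subgroup of order $p$. The map
$$R\otimes_{\bF_p}\bF_p^{\B G}\to R\otimes_{\bF_p}\bF_p^{\B H}$$
is descendable but not $\bE_\infty$-descendable.
\end{proposition}

\begin{proof}
Let $\chi$ be a faithful complex character of $G$, so that $\chi^p$ has kernel $H$. The mod $p$ Euler class of $\chi^p$ vanishes, so $\bF_p^{\B G}$ is a module retract of the cochains on $S(\chi^p)_{hG}$. The circle $S(\chi^p)$ is built from two cells with stabilizer $H$. This proves descendability for $R=\bF_p$, and the general case follows by base change.

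Consider the functor $F(X)=\Map_{\CAlg_{\bF_p}}(\bF_p^X,R)$ on $p$-finite anima. It preserves finite limits, so it is corepresented by a pro-$p$-finite anima. As $R\neq0$, we have $F(\emptyset)=\emptyset$, so this pro-object has a point. A point gives a natural map $F(X)\to X$. By the Yoneda lemma, this is a natural retraction of the evaluation map $X\to F(X)$.

Suppose that the $N$-fold join of our map has an augmentation. Let $X_N=((G/H)^{*N})_{hG}$, an anima over $\B G$. The $N$-fold join is $R\otimes_{\bF_p}\bF_p^{X_N}$, so we obtain a map $\bF_p^{X_N}\to R^{\B G}$ of $\bF_p^{\B G}$-algebras. Now let $X_N\to Y\to\B G$ be any factorization with $Y$ a $p$-finite anima. The resulting map $\bF_p^Y\to R^{\B G}$ is adjoint to a lift of $\B G\to F(\B G)$ through $F(Y)$. Applying the natural retraction, we see that $Y\to\B G$ has a section.

We construct a factorization with no section. Choose $h$ with $p^h>N$, and let $e\in k(h)^{2N}(\B G)$ be the Euler class of the sum of $N$ copies of $\chi^p$ in connective Morava $K$-theory. Its image in $K(h)^*(\B G)=K(h)^*[x]/(x^{p^{ah}})$ is $(v_hx^{p^h})^N$, which is nonzero because $a\geq2$. The cohomology groups of $\B G$ with coefficients in the truncations $\tau_{\leq m}k(h)$ are finite, so by the Milnor sequence $e$ remains nonzero in one of them. Let $Y$ be the fiber of the corresponding map
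$$e\colon\B G\to\Omega^\infty\Sigma^{2N}\tau_{\leq m}k(h).$$
It is $p$-finite, and $Y\to\B G$ has no section. But $G/H$ maps equivariantly to $S(\chi^p)$, so $(G/H)^{*N}$ maps equivariantly to the unit sphere of $N\chi^p$. Hence $e$ vanishes on $X_N$, and $X_N\to\B G$ factors through $Y$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:characterization}
Let $R$ be a $p$-local $\bE_\infty$-ring. Every descendable map of $\bE_\infty$-$R$-algebras is $\bE_\infty$-descendable if and only if $R\otimes\bF_p\we0$, if and only if $R$ is $L_n^f$-local for some $n$.
\end{corollary}

\begin{proof}
The last two conditions are equivalent by Proposition~\ref{prop:bounded}. If they hold, then $\D(S)$ is $L_n^f\bS$-linear for every $R$-algebra $S$, and Theorem~\ref{thm:height} applies. If they fail, apply Proposition~\ref{prop:charp} to $R\otimes\bF_p$.
\end{proof}

\end{document}
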